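\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Weak K-moduli of K3 surfaces and hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A boundary point of $\overline M_g$ is a curve, with no further data attached. One would like to compactify moduli of polarized Calabi--Yau varieties in the same way.

Stable pairs give projective compactifications once an ample divisor has been chosen on each variety \cite{KX20}. Natural choices are known in many cases \cite{Ale02, Bir26}, including K3 surfaces of every degree \cite{AE23}. However, the limit of the divisor is then part of the data, and it may move while the limit variety stays the same. For K3 surfaces there are also the partial compactifications of Friedman and Scattone \cite{FS86}, which are not proper, and Olsson's stack of log K3 surfaces \cite{Ols04}, which is not separated.

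Odaka recorded the following folklore problem as the \emph{weak K-moduli conjecture} \cite[Conj.~1.8]{Oda22}.

\begin{conj}\label{conj}
Every Deligne--Mumford moduli stack of polarized klt Calabi--Yau varieties has a proper Deligne--Mumford compactification over which the universal family extends to a family of polarized semi-log-canonical (slc) Calabi--Yau varieties that is \emph{effective}: distinct points have non-isomorphic fibers. If the stack is uniformized by a Hermitian symmetric domain, the compactification can be chosen so that its normalization is dominated by a toroidal one.
\end{conj}

The polarization may be replaced by a multiple. We take isomorphisms to respect polarizations, as we must, since a smooth K3 surface can have inequivalent polarizations of the same degree.

Effectivity is the substance of the conjecture, since extensions without it are known to exist for moduli of smooth varieties \cite[\S1.2]{Oda22}. The known cases listed there are abelian varieties \cite{Ale02}, K3 surfaces of degree 2 \cite{Sha80, AET23} and some special families of K3 surfaces. We prove the conjecture for K3 surfaces of every degree. All varieties are over $\C$.

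\begin{thm}\label{k3}
Let $d\geq 1$, and let $\cF_{2d}$ be the stack of primitively polarized K3 surfaces of degree $2d$ with Du Val singularities. It is a dense open substack of a proper Deligne--Mumford stack $\overline\cF_{2d}$, over which the universal family and a multiple of its polarization extend to a flat polarized family with the following properties.
\begin{enumerate}
\item Distinct points have non-isomorphic polarized fibers, and each stabilizer group acts faithfully on its fiber.
\item The fibers are slc with trivial dualizing sheaf. Their singularities are Du Val or of the form $(xy=0)$, $(xyz=0)$ or $(xy=zw=0)$.
\item The coarse space is a projective toroidal compactification. Its fan can be chosen to refine any given admissible fan.
\end{enumerate}
\end{thm}

In higher dimensions we obtain effectivity up to finite ambiguity. The terms in the next statement are defined in Paragraph~\ref{setup}.

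\begin{thm}\label{main}
Let $(\cS,\partial)$ be a base, and let $(\cX^\circ,L)\to\cS\setminus\partial$ be a polarized Calabi--Yau family that satisfies logarithmic Torelli. After a toroidal modification of $\cS$, the family and a power of $L$ extend to a flat family of polarized slc varieties with trivial dualizing sheaf, in which each polarized variety occurs over only finitely many points.
\end{thm}

\begin{cor}\label{hk}
Let $\cM$ be a connected component of the moduli stack of polarized hyperk\"ahler manifolds, of a deformation type for which automorphisms act faithfully on $H^*(X,\Q)$. Then $\cM$ has a proper Deligne--Mumford compactification with toroidal coarse space, over which the universal family extends as in Theorem~\ref{main}.
\end{cor}

This applies to manifolds of K3$^{[n]}$, generalized Kummer and OG10 type \cite{Bea83, Ogu20, MW17}. We do not prove injectivity in Corollary~\ref{hk}, and Conjecture~\ref{conj} remains open for arbitrary Calabi--Yau varieties.

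We begin with the families and the extensions that we use.

\begin{say}[Families and their periods]\label{setup}
A \emph{base} is a connected, smooth, proper Deligne--Mumford stack $\cS$ with projective coarse space, together with a normal crossing divisor $\partial$ whose irreducible components are smooth. Set $\cS^\circ=\cS\setminus\partial$. A \emph{polarized Calabi--Yau family} is a flat projective morphism $f:\cX^\circ\to\cS^\circ$ of relative dimension $n$, with a relatively ample line bundle $L$, such that
\begin{itemize}
\item the fibers have canonical singularities and trivial canonical sheaf,
\item the geometric generic fiber is smooth with Picard group $\mathbb Z$, and
\item the primitive part of $R^nf_*\Q$ extends from the locus of smooth fibers to a polarized variation of Hodge structure on $\cS^\circ$, with $F^n=f_*\omega_{\cX^\circ/\cS^\circ}$ and with unipotent monodromy along $\partial$.
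\end{itemize}
We also write $F^p$ for the canonical extensions of the Hodge bundles \cite{Sch73}. The family satisfies \emph{logarithmic Torelli} if the map
$$
T_{\cS}(-\log\partial)\to \mathcal{H}om(F^n,F^{n-1}/F^n)
$$
given by the Gauss--Manin connection is injective on the fiber over every point of $\cS$.

A \emph{toroidal modification} is a morphism of bases $\cS'\to\cS$ given by a projective subdivision of the cone complex of $\partial$ and a choice of finite index sublattices. It is logarithmically \'etale and an isomorphism over $\cS^\circ$, so it preserves all of the above conditions.

Near a point $s\in\cS$ we use an \'etale chart $T$, which we shrink freely in the \'etale topology. It has coordinates $t_1,\dots,t_r,u_1,\dots,u_q$ vanishing at $s$, and the components of $\partial$ are $\partial_j=(t_j=0)$. We set $T_0=\bigcap\partial_j$ and let $\Omega$ be a generator of $F^n$ on $T$.
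\end{say}

\begin{say}[Good extensions]\label{good}
We use the following consequence of repeated adjunction; see \cite[Thm.~4.54]{Kol23}.

\smallskip
(\ref{good}.1) Let $W$ be klt and let $g_1,\dots,g_e$ be regular functions such that $(W,\sum\dv g_i)$ is log canonical (lc). Then $(g_i):W\to\A^e$ is flat with slc fibers near the fiber over $0$.
\smallskip

Let $f:\cX\to\cS$ extend $\cX^\circ$. A \emph{stratum} of $\cX$ is an irreducible component of an intersection of components of $f^{-1}(\partial)$. We call the extension \emph{good} if
\begin{enumerate}
\item[(a)] $f$ is flat and projective with slc fibers, and $\Omega$ generates $\omega_{\cX/\cS}$,
\item[(b)] the components of $f^*\partial$ are normal and $\Q$-Cartier, and they are Cartier at the general point of every stratum, and
\item[(c)] every lc center of $(\cX,f^*\partial)$ is a stratum.
\end{enumerate}

Consider a good extension over a chart $T$. For a component $X_v$ of $f^*\partial_j$, let $X^v$ be the union of the other components of $f^*\partial_j$. Let $Y_j$ be the locus where at least two components of $f^*\partial_j$ meet.

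The components through a point $x\in X_s$ generate a finite subgroup of the local class group. On the corresponding abelian cover they have semi-invariant equations $x_v$. We normalize these so that $t_j=\prod x_v$, the product being over the components of $f^*\partial_j$. By (\ref{good}.1), the map
$$
\Phi=(x_v,u_i)
$$
from the cover to affine space is flat with slc fibers. Its fibers are Cohen--Macaulay, since the cover is klt. Taking invariants, we see that $X_v$, $X^v$, $X_v\cap X^v$ and $Y_j$ are flat over $\partial_j$ with reduced fibers, and that the fibers of $X^v$ are Cohen--Macaulay. Likewise the strata that lie over $T_0$ are flat over $T_0$. The irreducible components of their fibers over $s$ are the \emph{strata of} $X_s$.

We call $x$ \emph{semistable} if the cover is trivial and $\Phi$ is smooth at $x$.

\smallskip
(\ref{good}.2) If $\Phi$ is smooth at the point over $x$ and the covering group acts trivially on $\Phi^{-1}(0)$, then $x$ is semistable.
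\smallskip

Indeed, the group then fixes pointwise the preimage of the smallest stratum of $\cX$ through $x$. By (b) it acts freely over the general point of that stratum, so it is trivial.

In particular, the general point of every stratum of $X_s$ is semistable.
\end{say}

\begin{say}[Weights of vector fields]\label{weights}
Let $C$ be a point of $T_0$, or a smooth curve mapping to $T_0$, and let $\theta$ be a $\C$-linear derivation of $\cO_{X_C}$. Choose $m$ such that the $mX_v$ are Cartier. For each $j$, choose local equations $y_v$ of the $mX_v$ over $\partial_j$ with $\prod y_v=t_j^m$.

A derivation preserves the irreducible components of $X_C$ and their intersections. Hence $\theta(y_v)/y_v$ is regular in codimension 1 on the Cohen--Macaulay scheme $X^v\cap X_C$, so it is regular there. Since $Y_j\subset X^v$, we can define the \emph{weight}
$$
h_j(\theta)=\frac1m\sum_v\frac{\theta(y_v)}{y_v}\ \in\ H^0(Y_j\cap X_C,\cO).
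$$
It does not depend on the $y_v$, which are unique up to units with product 1. It is constant on each connected component of each fiber of $Y_j\cap X_C\to C$.
\end{say}

\begin{say}[What a fiber can forget]
We want to recover the limit of the periods from the fiber alone. There are three obstacles.
\begin{itemize}
\item Along a double divisor the family may have the form $xy=t\,g(z)$. The zeros of $g$ affect the periods but are invisible on the fiber. For instance, all the quartic pencils $x_0x_1x_2x_3+tq$ have the same central fiber.
\item A special fiber may have additional lc centers, such as cusps, and their smoothings carry periods too.
\item The equation $xy=t$ trivializes a line bundle along the double divisor, and the fiber does not come with these trivializations.
\end{itemize}
The first does not arise for good extensions, and Lemma~\ref{exist} shows that these exist after a toroidal modification. Lemma~\ref{centers} rules out the second: all lc centers of the fibers of a good extension are strata. Lemma~\ref{fields} deals with the third: up to a constant for each $j$, any locally constant functions on the $Y_j\cap X_s$ are the weights of a vector field.

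We first deduce the results from these three lemmas.
\end{say}

\begin{say}[Proof of Theorem~\ref{main}]
Take a good extension. Suppose that some polarized variety $X$ occurs over infinitely many points. The scheme of polarized isomorphisms is of finite type. So in some chart there is a smooth curve $C$, \'etale over a curve in $T_0$, with $X_C\cong X\times C$. Let $c$ be a coordinate on $C$. By Lemma~\ref{fields}, we can add a vertical vector field to $\partial/\partial c$ to get a derivation $\theta$ whose weights $h_j$ are functions of $c$ alone. If $Y_j$ is empty, put $h_j=0$. We show that at a general point of $C$ the nonzero logarithmic tangent vector
$$
\zeta=\frac{\partial}{\partial c}+\sum_j h_jt_j\frac{\partial}{\partial t_j}
$$
satisfies $\nabla_\zeta\Omega\in F^n$. This contradicts logarithmic Torelli.

\emph{Step 1: lifting $\theta$ to the log structure.} Set $B=C\times(\C^*)^r$, with coordinates $(c,a_j)$, and let $\tau$ be a coordinate on a disc. Pull the family back by
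$$
t_j=a_j\tau,\qquad u=u(c)+\tau\nu,
$$
where $\nu$ is a general vector. Call the result $W$. After shrinking $B$ and the disc, the fibers with $\tau\neq0$ are smooth. The locus $\tau=0$ is $W_0\cong X\times B$. Let $W^\circ\subset W_0$ be the open set of semistable points. By Lemma~\ref{centers}, its complement contains no lc center of a fiber. Hence it has codimension at least 2 in each fiber.

Near $W^\circ$ the family is given by the equations $\prod x_v=a_j\tau$. Thus $W^\circ$ has a log structure generated by $\tau$ and the $x_v$, and it is log smooth over $B$ times the standard log point. Put $\xi=\theta+\sum h_ja_j\,\partial/\partial a_j$. For a component $X_v$ over $\partial_j$, define
$$
\delta(x_v)=\frac{\xi(x_v)}{x_v}\ \text{ on } X^v,\qquad
\delta(x_v)=h_j-\sum_{w\neq v}\frac{\xi(x_w)}{x_w}\ \text{ on } X_v,
$$
where $w$ runs over the components over $\partial_j$. By the definition of $h_j$, the two expressions agree on the reduced intersection, so they give a regular function. We have $\xi(x_v)=x_v\delta(x_v)$ and $\sum\delta(x_v)=\xi(a_j)/a_j$. So, with $\delta(\tau)=0$, the derivation $\xi$ becomes a logarithmic vector field on $W^\circ$.

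The Lie derivative of the relative logarithmic $n$-form $\Omega$ along $\xi$ is a section of $\omega_{W_0/B}$ over $W^\circ$. It extends to $W_0$, so it is $\Omega$ times a function on $B$. Restrict to a local integral curve $B_1\subset B$ of the image of $\xi$ through a general point. Rescale $\Omega$ so that its Lie derivative vanishes. Then the lift of $\Omega$ to a logarithmic $n$-form on $W^\circ|_{B_1}$, taken modulo $d\tau/\tau$ and having zero contraction with $\xi$, is closed.

\emph{Step 2: two subspaces of the limit cohomology.} After taking a root of $\tau$ and shrinking $B$ in the \'etale topology, there is a resolution $V\to W$ with the following properties. It is an isomorphism for $\tau\neq0$. The divisor $V_0=(\tau=0)$ is reduced and has simple normal crossings relative to $B$. The preimage $E$ of $W_0\setminus W^\circ$ is a union of components of $V_0$. Set $U=V_0\setminus E$.

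For $b\in B_1$ let $\psi$ be the complex of nearby cycles on $V_{0,b}$. It is computed by the relative logarithmic de Rham complex, also after restriction to $U_b$ or to $E_b$, and $H_b=H^n(V_{0,b},\psi)$ is the limit cohomology \cite{Ste76}. Put
\begin{align*}
I&=\operatorname{im}\bigl(H^n_c(U_b,\psi)\to H_b\bigr)=\ker\bigl(H_b\to H^n(E_b,\psi)\bigr),\\
K&=\ker\bigl(H_b\to H^n(U_b,\psi)\bigr).
\end{align*}
These subspaces are defined over $\Q$, locally constant in $b$ and stable under the logarithm $N$ of the monodromy. By Poincar\'e duality they are orthogonal for the intersection form $Q$.

No component of $E$ is an lc place, by Lemma~\ref{centers}. So $\Omega$, as a section of the relative dualizing sheaf of $V$, vanishes along $E$. Therefore its class lies in $I$, and so does its derivative $\eta$ along $B_1$. By Step 1, $\Omega|_U$ has a closed lift, so its class in $H^n(U_b,\psi)$ is flat. Thus $\eta\in I\cap K$.

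\emph{Step 3: positivity.} For $\operatorname{Im}z\gg0$, the filtration $e^{zN}F^\bullet$ is a polarized Hodge structure on the primitive part of $H_b$ \cite{Sch73}. Its top piece is spanned by $\Omega_z=e^{zN}\Omega\in I$. By Griffiths transversality, $\eta_z=e^{zN}\eta\in I\cap K$ lies in the next piece. Since $I$ is real and orthogonal to $K$,
$$
Q(\eta_z,\overline{\Omega_z})=0\quad\text{and}\quad Q(\eta_z,\overline{\eta_z})=0.
$$
The first equality says that $\eta_z$ has type $(n-1,1)$. The second then gives $\eta_z=0$ by the Hodge--Riemann relations. So the line $F^n$ is stationary along $B_1$. The tangent vector of $B_1$ maps to $\zeta$, hence $\nabla_\zeta\Omega\in F^n$. \qed
\end{say}

\begin{say}[Proof of Corollary~\ref{hk}]\label{hkproof}
The argument includes K3 surfaces. Let $D$ be the period domain and $\Gamma$ the polarized monodromy group. A sufficiently high level structure on the whole cohomology gives a Galois cover $M'\to\cM$ by a variety, with group $G$.

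Every point of $D$ is the period of a marked manifold on which the polarization class is nef and big; see \cite[Thm.~5.16]{Mar11} and \cite[\S8.3]{OO21}. The Kuranishi families of these manifolds show that the universal family extends, locally on $D$, to a smooth family with a nef and big line bundle. With the global Torelli theorem \cite[Thm.~1.10]{Mar11}, this identifies $M'$ with an open subset of $\Gamma'\backslash D$, where $\Gamma'\subset\Gamma$ is a neat normal subgroup of finite index. The stack of polarized klt Calabi--Yau varieties is separated and Deligne--Mumford. So the ample models of the local families glue to a $G$-equivariant algebraic family on $\Gamma'\backslash D$.

Choose a projective $\Gamma$-admissible fan that is regular for $\Gamma'$ \cite{AMRT}, and subdivide it barycentrically. Let $S'$ be the resulting compactification of $\Gamma'\backslash D$. Then $\cS=[S'/G]$ is a base. Unless $D$ is a point, in which case there is nothing to prove, the very general fiber has Picard group $\mathbb Z$. The local smooth families provide the variation of Hodge structure required in Paragraph~\ref{setup}.

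For the variation on primitive $H^2$, the connection identifies $T_{\cS}(-\log\partial)$ with $\mathcal Hom(F^2,F^1/F^2)$ \cite[Prop.~3.4]{Mum77}. The variation $\operatorname{Sym}^{n/2}H^2$ is a direct summand of $H^n$ and contains $F^n$. Hence logarithmic Torelli holds, and Theorem~\ref{main} applies. The coarse space of a toroidal modification of $\cS$ is the toroidal compactification for a finer fan. \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{k3}]
Start with the base of Paragraph~\ref{hkproof}, for a fan refining the given one, and take a good extension over a toroidal modification $\cS$. Here $\cS^\circ=[\Gamma\backslash D]$.

\emph{Step 1: the singularities.} Suppose that $r+k$ components of $f^*\partial$ pass through $x\in X_s$. Then $\Phi^{-1}(0)$ has dimension $2-k$.

If $k=0$, then $X_s$ is klt at $x$ by Lemma~\ref{centers}. It is Gorenstein, hence at worst Du Val. If $k=1$, then $\Phi^{-1}(0)$ is a smooth curve, because a node would make $x$ an lc center that is not a stratum. The covering group fixes the residue of $\Omega$, which generates the canonical sheaf of this curve. So the group acts trivially on the curve. If $k=2$, then $\Phi^{-1}(0)$ is a reduced point. In the last two cases $x$ is semistable by (\ref{good}.2), so the family is given by one of
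$$
(xy=t_1),\qquad (xyz=t_1),\qquad (xy=t_1,\ zw=t_2).
$$
This proves (2).

The fibers over $\partial$ are not normal, since the monodromy there is infinite. The points of $\cS^\circ$ are distinguished by their polarized fibers. It remains to consider $s,s'\in\partial$ with a polarized isomorphism $g:X_s\to X_{s'}$, and to prove that $s=s'$. We use $g$ to identify both surfaces with $X=X_s$, and we use primes for the objects attached to $s'$.

\emph{Step 2: matching the two smoothings to first order.} Let $R=\coprod_j(Y_j\cap X)$. This curve depends only on $X$. It is obtained from the double curve by separating $(x=y=0)$ from $(z=w=0)$ at each point of the form $(xy=zw=0)$.

Near a point of $R$, the first family gives two or three functions $x_v$ whose product is some $t_j$. The second gives functions $x'_v$. The ideals $(x_v)\subset\cO_X$ depend only on $X$ and the point of $R$. So, after reordering, $x'_v=e_vx_v$ on $X$ for some units $e_v$. The function
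$$
\rho=\prod_v e_v\big|_R
$$
is independent of all choices. It is a unit on the proper reduced curve $R$, so it is locally constant.

Composing $g$ with $\exp\theta$, for a vector field $\theta$ on $X$, multiplies $\rho$ by $\exp h_j(\theta)$ on $Y_j\cap X$. This does not affect $c_1(L)$. Rescaling $t_j$ multiplies $\rho$ by an arbitrary nonzero constant on $Y_j\cap X$. By Lemma~\ref{fields}, we may therefore assume that $\rho=1$.

At a point $(xy=zw=0)$, write
$$
x'=e_1x,\quad y'=e_2y,\quad z'=e_3z,\quad w'=e_4w.
$$
Since $\rho=1$, we have $e_1e_2=1+\alpha x+\beta y=(1+\alpha x)(1+\beta y)$ on $X$. Dividing $e_1$ by $1+\beta y$ and $e_2$ by $1+\alpha x$ changes neither $e_1x$ nor $e_2y$. So we may assume that $e_1e_2=1$, and likewise that $e_3e_4=1$.

\emph{Step 3: Kulikov models.} Choose an arc through $s$ with $t_j=\tau+O(\tau^2)$ for all $j$ and with smooth general fiber. Choose such an arc through $s'$ as well. The total spaces over these arcs are smooth, except for the ordinary double points $(xy=zw)$ and possibly the Du Val points of $X$.

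The Milnor lattice of a Du Val point embeds in $H^2$ of the general fiber. The monodromy acts on it with finite order and is unipotent, so it acts trivially. By Brieskorn's theorem, these points have a simultaneous resolution without base change. On $X$ it induces the minimal resolution.

At an ordinary double point, blow up the ideal $(x,z)$ in the first family and the ideal $(x',z')$ in the second. The first central fiber becomes, locally,
$$
\{x\mu=z\lambda,\ w\mu=y\lambda\}\subset X\times\mathbb P^1_{[\lambda:\mu]}.
$$
Since $e_1e_2=e_3e_4=1$, the map $[\lambda:\mu]\mapsto[e_1\lambda:e_3\mu]$ identifies it with the second, over $X$.

We have obtained two analytic Kulikov models with the same central fiber $\widetilde X$ and the same class $c_1(L)\in H^2(\widetilde X,\mathbb Z)$. By \cite[Thm.~5.10]{Fri83}, $\widetilde X$ has a unique smoothing component. This component is smooth, and its singular fibers lie over a smooth divisor. Both models are pulled back from it by arcs that cross this divisor transversally at the origin. By the nilpotent orbit theorem, they have the same monodromy and the same nilpotent orbit, under an isometry of integral cohomology that preserves the polarization class. These data determine the limit of an arc in any toroidal compactification \cite{AMRT}. Hence $s=s'$.

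\emph{Step 4: removing superfluous stabilizers.} Let $\mathcal P$ be the stack of polarized projective surfaces, a polarization being a section of the relative Picard scheme. The classifying map $\cS\to\mathcal P$ has finite relative inertia. By \cite[Thm.~3.1]{AOV11}, it factors through its relative coarse space as
$$
\cS\to\overline\cF_{2d}\to\mathcal P,
$$
with the second map representable. The stack $\overline\cF_{2d}$ is normal, proper and Deligne--Mumford, and it has the same coarse space as $\cS$. This gives (1) and (3).

Finally, $\cF_{2d}$ is smooth with coarse space $\Gamma\backslash D$, and $\cS^\circ\to\cF_{2d}$ is an isomorphism over the locus of smooth surfaces \cite[Thm.~5.4]{AE25}. So the image of $\cS^\circ$ in $\overline\cF_{2d}$ is finite and birational over $\cF_{2d}$, hence isomorphic to it. \qed
\end{say}

Our construction of good extensions combines toroidal reduction with a relative minimal model program over a smooth base, as in \cite{KX20} and \cite[\S1.2]{Oda22}. We run the program first, so that the base changes only along its boundary.

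\begin{lem}\label{exist}
After a toroidal modification of $\cS$, every polarized Calabi--Yau family has a good extension, on which a power of $L$ extends to a relatively ample line bundle.
\end{lem}

\begin{proof}
\emph{Step 1: the poles of the volume form.} Over a chart, consider
$$
\omega=\Omega\wedge\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}\wedge du_1\wedge\dots\wedge du_q.
$$
By \cite{Sch73}, the integral of $|\Omega|^2$ over the fibers is bounded above by a polynomial in the $-\log|t_j|$. It is bounded below by a positive constant near a general point of $\partial_j$.

By Fubini's theorem, the upper bound shows that $\prod|t_j|^{2\epsilon}\prod|u_i|^{2\epsilon-2}|\omega|^2$ is locally integrable over $T$ for every $\epsilon>0$. Hence
\begin{equation}
\omega/(u_1\cdots u_q)\ \text{ has at most simple poles on every normal model over } T. \tag{\ref{exist}.1}
\end{equation}
The lower bound shows that $|\omega|^2$ is not integrable over a neighborhood of a general point of $\partial_j$. So on a log resolution, $\omega$ has a pole along some divisor that dominates $\partial_j$.

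\emph{Step 2: a minimal model of the coarse space.} Let $S$, $S^\circ$ and $Z^\circ$ be the coarse spaces of $\cS$, $\cS^\circ$ and $\cX^\circ$. Let $\Theta^\circ$ be the branch divisor on $Z^\circ$, with its standard coefficients. The pair $(Z^\circ,\Theta^\circ)$ is klt. A power of $\omega_{\cS}(\partial)\otimes F^n$ descends to $S$. So $\dv\omega$ is a well defined $\Q$-divisor on any normal model of $Z^\circ$ over $S$. It equals $-\Theta^\circ$ on $Z^\circ$.

Take a projective closure of $Z^\circ$ over $S$ and a log resolution $Z$ of it. Let $\Theta$ be the birational transform of $\Theta^\circ$ plus the reduced union of all divisors that are exceptional or lie over $\partial$. Then
$$
K_Z+\Theta\sim_{\Q,S}E:=\dv\omega+\Theta.
$$
By Step 1, $E$ is effective, and each component of $\partial$ is dominated by a divisor that is not in $E$.

Finitely many steps of a minimal model program with scaling over the closure of $Z^\circ$ contract the divisors that are exceptional over the klt pair $(Z^\circ,\Theta^\circ)$. These steps contract only components of $E$. Afterwards $E$ lies over $\partial$, and it is \emph{very exceptional}: it is vertical, and each prime divisor of $S$ is dominated by a prime divisor not in $E$. For a $\Q$-factorial dlt pair in this situation, the minimal model program with scaling over $S$ terminates and contracts $E$ \cite[Thm.~1.8]{Bir12}. So we may assume that $(Z,\Theta)$ is $\Q$-factorial and dlt, with $\dv\omega=-\Theta$.

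Over $S^\circ$, the varieties $Z$ and $Z^\circ$ are isomorphic in codimension 1. The fibers of $Z^\circ\to S^\circ$ are irreducible and the generic fiber of $f$ has Picard group $\mathbb Z$. So every Weil divisor on $Z^\circ$ is $\Q$-linearly equivalent over $S^\circ$ to a multiple of $L$. Applying this to an ample divisor on $Z$ shows that $Z|_{S^\circ}=Z^\circ$.

Let $\cX$ be the normalization of $Z\times_S\cS$ in $\cX^\circ$, and let $\Delta$ be the reduced preimage of $\partial$. The coarse space of $\cX$ is $Z$. Therefore
\begin{equation}
\begin{gathered}
\dv\omega=-\Delta,\ \text{the components of $\Delta$ are $\Q$-Cartier,}\\
\text{and $(\cX,\Delta)$ is lc, all its lc centers being strata.}
\end{gathered}\tag{\ref{exist}.2}
\end{equation}
These conditions imply that $\cX$ with any one component of $\Delta$ is a plt pair. So the components are normal.

\emph{Step 3: subdivision.} As in Paragraph~\ref{good}, take the local abelian cover on which the components of $\Delta$ have equations $x_v$. By (\ref{good}.1), it is flat with slc fibers over the affine space $\A^e$ with coordinates $x_v$. In particular, $(\cX,\Delta)$ is toroidal at the general point of each stratum; compare \cite[\S5]{dFKX17}. So it has a cone complex, which maps to the cone complex of $(\cS,\partial)$.

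By \cite[Thm.~2.7]{ALT18}, a map of cone complexes becomes semistable after a projective subdivision and a change of lattices in the target, followed by base change and a projective subdivision of the source. Semistable means that all cones are regular, and that each maps onto a cone, surjectively on lattices. The change of the target is our toroidal modification $\cS'\to\cS$.

The subdivision of the source is realized by the normalized blow-up of an ideal that is locally generated by monomials in the $x_v$. On a local cover, this is the pull-back of a simplicial toric modification of $\A^e$. The pull-back is normal, because the map to $\A^e$ is flat with reduced Cohen--Macaulay fibers. Its exceptional divisors are the preimages of the toric ones. So they are lc places and they are $\Q$-Cartier. The lc places themselves are the monomial valuations at the general points of the strata, so their new centers are again strata. Thus (\ref{exist}.2) is preserved. It is also preserved by the normalized pull-back to $\cS'$, which does not change the coarse space of the blow-up.

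Rename the result $f:\cX\to\cS$. Semistability of the map of complexes gives $f^*\partial=\Delta$, and it shows that the components of $\Delta$ are Cartier at the general point of each stratum. Since $\dv\omega=-f^*\partial$, the form $\Omega$ generates $\omega_{\cX/\cS}$. By (\ref{exist}.1), the pair $\bigl(\cX,f^*\partial+\sum(u_i=0)\bigr)$ is lc over each chart. By (\ref{good}.1), $f$ is flat with slc fibers. So the extension is good.

Over $\cS^\circ$, a power of any relatively ample line bundle agrees with a power of $L$, up to a line bundle from the base. The latter extends to $\cS$, so we can remove it.
\end{proof}

\begin{lem}\label{centers}
For a good extension, every lc center of every fiber $X_s$ is a stratum of $X_s$.
\end{lem}

\begin{proof}
Shrink $T$ so that every stratum meets $X_s$. Let $k$ be the largest codimension of a stratum of $X_s$. Below, $P$ runs over the strata of $\cX$ over $T_0$ whose fibers have codimension $k$.

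For $s'\in T_0$, choose an arc through $s'$ with $t_j=\tau+O(\tau^2)$ and with smooth general fiber. By the nilpotent orbit theorem,
$$
\int_{X_\tau}|\Omega|^2=p_{s'}(-\log|\tau|)+o(1),
$$
where $p_{s'}$ is a polynomial whose coefficients are continuous in $s'$.

The lc places of the family over the arc, with its central fiber as boundary, form the essential skeleton. This is a cell complex of pure dimension \cite[Thm.~4.1.4]{NX16}. By adjunction, the centers of its points are the lc centers of $X_{s'}$. By \cite[Thm.~A]{BJ17}, the degree of $p_{s'}$ is the dimension of the skeleton, and its leading coefficient is a sum of positive contributions from the top dimensional cells. Each component of $P_{s'}$ is the center of a $k$-dimensional cell, which is a product of simplices. When these cells are top dimensional, they contribute
$$
c_P\int_{P_{s'}}|\Res\Omega|^2,
$$
where $c_P>0$ depends only on the shape of the cell.

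For general $s'$, all lc centers of $X_{s'}$ are strata, by (c) and Bertini's theorem. So $p_{s'}$ has degree $k$ and leading coefficient
\begin{equation}
\sum_Pc_P\int_{P_{s'}}|\Res\Omega|^2. \tag{\ref{centers}.1}
\end{equation}
By continuity $p_s$ has degree at most $k$. Hence the skeleton at $s$ has dimension exactly $k$.

Now let $s'$ tend to $s$ along a general disc in $T_0$. Over this disc $(P,P_s)$ is lc, and $\Res\Omega$ generates the relative canonical sheaf. The integrals in (\ref{centers}.1) stay bounded. Apply \cite[\S8]{BJ17}, which allows forms with zeros, to a resolution of this family. It shows that the dual complex of the lc places has dimension 0. By the connectedness theorem, the only lc places are then the components of $P_s$. The same result now shows that $\int_{P_{s'}}|\Res\Omega|^2$ tends to $\int_{P_s}|\Res\Omega|^2$.

So (\ref{centers}.1) is the leading coefficient for $s'=s$ too, and the skeleton at $s$ has no other top dimensional cells. As it has pure dimension, it is the union of the closed cells over the components of the $P_s$. The centers of the points of these closed cells are strata.
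\end{proof}

\begin{lem}\label{fields}
For a good extension, after shrinking $T$, there are finitely many vertical vector fields $\theta_v$ on $f^{-1}(T_0)$ with the following property. For every $s'\in T_0$ and all locally constant functions $g_j$ on $Y_j\cap X_{s'}$, there is a linear combination $\theta$ of the $\theta_v$ such that each $h_j(\theta)-g_j$ is constant. Its coefficients can be taken to be fixed linear functions of the values of the $g_j$.
\end{lem}

\begin{proof}
Fix $j$ with $Y_j\neq\emptyset$. The schemes $X_v$, $X_v\cap X^v$ and $Y_j$ are proper and flat over $\partial_j$ with reduced fibers. So we may assume that each of their connected components has connected fibers. Write $\partial'$ for the divisor cut out on $\partial_j$ by the other components of $\partial$.

The residue $\omega_v$ of $\omega$ along $X_v$ has divisor $-(X_v\cap X^v)-f^*\partial'$. Over the generic point of $\partial_j$, the pair $(X_v,X_v\cap X^v)$ is thus an lc Calabi--Yau pair. By (c), its non-klt locus is its boundary.

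Suppose that this boundary is disconnected. By \cite[Prop.~4.37]{Kol13}, applied to a dlt modification, it consists of two disjoint prime divisors $P_+$ and $P_-$. Moreover, $X_v$ is crepant birational over $\partial_j$ to $P_+\times\mathbb P^1$, with $P_+$ and $P_-$ corresponding to $z=0$ and $z=\infty$. Therefore
$$
\omega_v=\frac{dz}{z}\wedge\eta,
$$
where $\eta$ is the pull-back of the residue of $\omega_v$ along $P_+$.

On a log resolution of $P_+$, that residue has at most simple poles, and by (c) they all lie over $\partial'$. The rational map from $X_v$ to this resolution is defined in codimension 1. So, in codimension 1, the form $\eta$ is logarithmic along $f^*\partial'$ and regular elsewhere. The vector field $\theta_v=z\,\partial/\partial z$ is characterized by the fact that its contraction with $\omega_v$ is $\eta$. Comparing poles, we find that $\theta_v$ is regular in codimension 1, is tangent to $f^*\partial'$ and vanishes along $P_+\cup P_-$. Since $X_v$ is normal, $\theta_v$ is regular. Since $X_v\cap X^v$ is reduced, $\theta_v$ extends by zero to $f^{-1}(\partial_j)$. It is vertical, so it restricts to $f^{-1}(T_0)$.

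For $i\neq j$ we have $\theta_v(t_i)=0$, so $h_i(\theta_v)=0$. The weight $h_j(\theta_v)$ is the restriction of a regular function on $Y_j$, given by the same formula, and we can compute it at general points. It equals $1$ on the connected component of $Y_j$ that contains $P_+$, it equals $-1$ on the one that contains $P_-$, and it is $0$ on the others.

Form a graph whose vertices are the connected components of $Y_j$, with one edge for each $v$ such that $X_v\cap X^v$ is disconnected. Every other $X_v$ meets only one connected component of $Y_j$. As $f^{-1}(\partial_j)$ is connected, so is the graph. Hence the $h_j(\theta_v)$ span the space of functions on the vertices with sum 0. Together with the constants they span all functions on the vertices. Doing this for each $j$ proves the lemma.
\end{proof}

\end{document}
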